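\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathscr E}
\newcommand{\LL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\dist}{\mathsf d}
\newcommand{\Pt}{\mathsf P}
\newcommand{\Ht}{\mathsf H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\GE}{\mathrm{GE}}
\newcommand{\TE}{\mathrm{TE}}
\newcommand{\WC}{\mathrm{WC}}
\newcommand{\PCP}{\mathrm{PCP}}
\newcommand{\Test}{\mathrm{Test}}
\DeclareMathOperator{\Ent}{Ent}
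\DeclareMathOperator{\Act}{Act}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dive}{div}

\title{Entropy convexity, transport estimates, and Brownian couplings on spaces with distribution-valued Ricci bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tamed spaces have Ricci curvature bounded from below by a measure or a distribution $\kappa$. They have so far been described in Eulerian terms, through Bochner's inequality and gradient estimates. We give a Lagrangian description. Let $(X,\dist,\m)$ be infinitesimally Hilbertian, $\m$ a probability measure with finite second moment, and $\kappa$ a signed measure in the Kato class. With no a priori curvature bound, we prove that being tamed by $\kappa$ is equivalent to each of
\begin{itemize}
\item a curvature-dimension condition $\CD(\kappa,\infty)$ of Lott--Sturm--Villani type, which remains meaningful on nonconvex domains, and
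\item a $W_2$-contraction estimate for the heat flow with a Feynman--Kac weight.
\end{itemize}
For any moderate distribution $\kappa$, with additive functional $A$, and for possibly infinite $\m$, we prove that the space is tamed by $\kappa$ if and only if almost every curve $\gamma$ can be moved by coupled Brownian motions $B^s$, starting in $\gamma_s$, such that
\[
\dist\big(B^a_t,B^b_t\big)\le\int_a^b \e^{-A_t(B^s)}\,|\dot\gamma_s|\dd s .
\]
\end{abstract}

\tableofcontents

\section{Introduction}

We fix a complete separable metric space $(X,\dist)$ and a Borel measure $\m$ which has full support and is finite on bounded sets. We assume that the Cheeger energy $\E(f)=\int\Gamma(f)\dd\m$, where $\Gamma(f)=|\nabla f|^2$, is quadratic and that the heat semigroup $\Pt_t=\e^{t\Delta}$ preserves constants. We write $\Ht_t$ for the dual semigroup on measures and $(\PP_x,B)$ for the diffusion with generator $\Delta$, called Brownian motion. A \emph{test plan} is a probability measure $\pi$ on absolutely continuous curves $\gamma\colon[0,1]\to X$ whose marginals $\mu_s$ satisfy $\mu_s\le C\m$ and whose action
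\[
\Act(\pi):=\int_0^1\!\!\int|\dot\gamma_s|^2\dd\pi\dd s
\]
is finite. By $\mathscr P_2(X)$ we denote the probability measures with finite second moment.

A lower Ricci bound can be expressed in an Eulerian way, by Bochner's inequality, or in a Lagrangian way, by optimal transport \cite{LV,Stu06}. The two agree for constant bounds by Ambrosio, Gigli and Savar\'e \cite{AGS15}. They agree for lower semicontinuous, lower bounded functions on $\RCD(K,\infty)$ spaces by Braun, Habermann and Sturm \cite{BHS}.

Many natural spaces only admit a bound which is a measure or a distribution. For a compact Riemannian manifold with boundary, it is
\begin{equation}\label{example}
\kappa=k\,\mathrm{vol}+\ell\,\mathrm{vol}_{\partial X},
\end{equation}
where $k$ and $\ell$ are the least eigenvalues of the Ricci tensor and of the second fundamental form \cite{Hsu02,Wang}. Sturm \cite{Stu20} and Erbar, Rigoni, Sturm and Tamanini \cite{ERST} built a theory of such \emph{tamed spaces}, continued for instance in \cite{Bra,BRRT}. This theory is Eulerian, and to our knowledge no Lagrangian characterization has been found. The usual formulations break down already for \eqref{example}. If the boundary is not convex, geodesics run along it, so the entropy can be infinite inside a Wasserstein geodesic, and $\kappa$ cannot be integrated along the curves involved.

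We provide such a characterization.

\begin{thm}\label{main}
Let $\m\in\mathscr P_2(X)$ and let $\kappa$ be a signed measure in the Kato class. For every $p\in[2,\infty)$, the following are equivalent:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item the space is tamed by $\kappa$, that is, $\GE_1(\kappa)$ holds,
\item the curvature-dimension condition $\CD(\kappa,\infty)$,
\item the Wasserstein contraction estimate $\WC(\kappa)$,
\item the transport estimate $\TE_p(\kappa)$,
\item the pathwise coupling property $\PCP(\kappa)$.
\end{enumerate}
The equivalence of \textnormal{(i)} and \textnormal{(v)} holds for every moderate distribution $\kappa$, without the assumption $\m\in\mathscr P_2(X)$.
\end{thm}

The next subsections define these properties, compare them with earlier work, and indicate where each implication is proved.

\subsection{Eulerian formulation of distribution-valued Ricci bounds}

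In \cite{ERST}, a continuous additive functional $A$ of Brownian motion is attached to each distribution $\kappa$ that lies quasi-locally in the dual of $W^{1,2}$. If $\kappa=k\,\m$, then $A_t=\int_0^tk(B_r)\dd r$. In \eqref{example}, an integral of $\ell$ against the boundary local time is added. Put
\[
\Pt^{q\kappa}_tf(x):=\EE_x\big[\e^{-qA_t}f(B_t)\big],\qquad w_t:=\Pt_t^{2\kappa}1 .
\]
One calls $\kappa$ \emph{$q$-moderate} if $\sup_{t\le1}\|\Pt_t^{q\kappa}1\|_\infty<\infty$, and \emph{moderate} if this holds for $q=1$. A signed measure $\kappa$ is in the \emph{Kato class} if $|\kappa|$ is smooth and its additive functional satisfies $\|\EE_\cdot[A_t^{|\kappa|}]\|_\infty\to0$ as $t\downarrow0$. Such measures are $q$-moderate for all $q$, and \eqref{example} is one of them.

\begin{defn}
For $q$-moderate $\kappa$, the gradient estimate $\GE_q(\kappa)$ is the inequality
\[
|\nabla\Pt_tf|^q\le\Pt_t^{q\kappa}\big(|\nabla f|^q\big)\quad\m\text{-a.e., for all }f\in W^{1,2}\text{ and }t>0.
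\]
The space is \emph{tamed by $\kappa$} if $\GE_1(\kappa)$ holds.
\end{defn}

Up to the normalization of time, this is equivalent to the definition by Bochner's inequality in \cite{ERST}.

\subsection{Lagrangian formulation of distribution-valued Ricci bounds}

Let $\m\in\mathscr P_2(X)$ and let $\kappa$ be $2$-moderate. For a bounded probability density $u$, put $\Ent(u\m):=\int u\log u\dd\m$ and $I(u\m):=\int\Gamma(u)/u\dd\m$, with $I(u\m):=\infty$ if $u\notin W^{1,2}$. For a function or a constant $\tau\ge0$, define the weighted action
\[
\Act_\tau(\pi):=\int_0^1\!\!\int w_{\tau(s)}(\gamma_s)\,|\dot\gamma_s|^2\dd\pi\dd s .
\]
Let $\mathrm g(s,r):=\min\{s(1-r),r(1-s)\}$.

\begin{defn}\label{defCD}
The condition $\CD(\kappa,\infty)$ holds if the following is true for every test plan $\pi$, with marginals $\mu_s$, and every finite measure $\sigma\ge0$ on $(0,1)$. With $\tau(s):=\int\mathrm g(s,r)\dd\sigma(r)$, there is a test plan $\pi'$ whose marginals $\nu_s$ satisfy $\nu_0=\mu_0$, $\nu_1=\mu_1$ and
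\begin{multline}\label{CD}
\int\big[\Ent(\nu_r)-(1-r)\Ent(\mu_0)-r\Ent(\mu_1)\big]\dd\sigma(r)+\frac12\int_0^1\tau'(s)^2\,I(\nu_s)\dd s\\
\le\frac12\big(\Act_\tau(\pi)-\Act(\pi')\big).
\end{multline}
Here $0\cdot\infty=0$. If the term containing $I$ is omitted, we call the condition $\CD_0(\kappa,\infty)$.
\end{defn}

Thus $\pi'$ need not be a geodesic, but it pays for its excess action. As motivation, take $\kappa=k\,\m$, $\sigma=\varepsilon\delta_r$, and a geodesic plan $\pi$. Formally, $w_{\tau(s)}=1-2\varepsilon\,\mathrm g(s,r)\,k+o(\varepsilon)$ and the term with $I$ is of order $\varepsilon^2$. The terms of order $\varepsilon$ in \eqref{CD} then give
\[
\Ent(\mu_r)\le(1-r)\Ent(\mu_0)+r\Ent(\mu_1)-\int_0^1\!\!\int\mathrm g(s,r)\,k(\gamma_s)\,|\dot\gamma_s|^2\dd\pi\dd s,
\]
which is Sturm's condition $\CD(k,\infty)$ \cite{Stu15}. For bounded lower semicontinuous $k$ on an $\RCD(K,\infty)$ space, the two conditions are in fact equivalent, by \cite[Theorem 1.1]{BHS} and Theorem \ref{main}. The implication from (i) to (ii) is Proposition \ref{toCD}.

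The Fisher information can be dropped at the price of a qualitative assumption. Put $\Test:=\{f\in\mathrm{Dom}(\Delta)\cap L^\infty:\Delta f\in W^{1,2}\cap L^\infty\}$, and call the space \emph{regular} if
\begin{enumerate}[label=(R\arabic*)]
\item $\|\nabla\Pt_tf\|_\infty\le C(t\wedge1)^{-1/2}\|f\|_\infty$ for all $f\in L^\infty$ and $t>0$, and
\item $\Gamma(f)\in W^{1,2}$ for all $f\in\Test$.
\end{enumerate}

\begin{thm}\label{plain}
Let $\m\in\mathscr P_2(X)$ and let $\kappa$ be in the Kato class. The space is tamed by $\kappa$ if and only if it is regular and satisfies $\CD_0(\kappa,\infty)$.
\end{thm}

In particular, a space tamed by some Kato class measure is regular. Regularity therefore plays the role that the standing $\RCD(K,\infty)$ assumption has in \cite{BHS}. We do not know whether it can be removed from Theorem \ref{plain}. The proof, in Section \ref{sec:bochner}, is a second variation along curves that are only approximately geodesic.

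\subsection{Weighted contraction estimates}

\begin{defn}
The estimate $\WC(\kappa)$ holds if every test plan $\pi$, with marginals $\mu_s$, satisfies
\[
W_2^2(\Ht_t\mu_0,\Ht_t\mu_1)\le\Act_t(\pi)\quad\text{for all }t>0 .
\]
\end{defn}

For constant $\kappa=K$, the weight is $\e^{-2Kt}$. For lower semicontinuous functions, an estimate of this form is derived from $\GE_1$ in \cite[Section 5.3]{BHS}. On nonconvex domains, transport estimates and the gradient flow of the entropy have been obtained by conformal changes that make the boundary convex \cite{Wang,LS}. Those results give consequences of a curvature bound, whereas $\WC(\kappa)$ determines the bound. We derive (iii) from (ii) in Proposition \ref{toWC}. The way back to (i) starts with Proposition \ref{toWG} and is completed in Section \ref{sec:bochner}.

\subsection{Pathwise coupling along curves}

Our starting point is the main idea of \cite{BHS}. There, the Feynman--Kac weight is placed inside the transport cost and evaluated along the coupled paths. This extends Kuwada's duality \cite{Kuw} to variable curvature and, in the limit $p\to\infty$, gives a pathwise coupling. The weight in \cite{BHS} averages $k$ over a geodesic between two particles, and the proofs localize to regions where $k$ is almost constant. Neither step is available for a distribution. We instead couple a whole curve of particles, so that every particle carries its own weight.

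Let $T\subset(0,\infty)$ be countable and dense. A \emph{Brownian deformation} of a test plan $\pi$ is a family of $X$-valued random variables $B^s_t$, $s\in[0,1]$, $t\in T\cup\{0\}$, with three properties:
\begin{itemize}
\item the curves $s\mapsto B^s_t$ are absolutely continuous;
\item the curve $\gamma_s:=B^s_0$ has law $\pi$;
\item for every $s$, conditionally on $\gamma$, the process $B^s$ is Brownian motion starting in $\gamma_s$, observed at the times in $T$.
\end{itemize}
As $T$ is dense, $A^s_t:=A_t(B^s)$ is well defined. We write $|\partial_sB^s_t|$ for the metric speed in $s$.

\begin{defn}
For $p<\infty$, the estimate $\TE_p(\kappa)$ holds if for all $\pi$ and $T$ there is a Brownian deformation such that, for every $t\in T$, almost surely and for a.e.\ $s$,
\[
\EE\big[\e^{pA^s_t}\,|\partial_sB^s_t|^p\,\big|\,\gamma\big]\le|\dot\gamma_s|^p .
\]
The property $\PCP(\kappa)=\TE_\infty(\kappa)$ requires instead that $|\partial_sB^s_t|\le\e^{-A^s_t}|\dot\gamma_s|$.
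\end{defn}

\begin{thm}\label{duality}
Let $q\in[1,2]$, $1/p+1/q=1$, and let $\kappa$ be a $q$-moderate distribution. Then $\GE_q(\kappa)$ and $\TE_p(\kappa)$ are equivalent.
\end{thm}

This is proved in Section \ref{sec:coupling}. For Kato class measures, the coupling is jointly continuous and the bound holds at all real times (Proposition \ref{continuous}). On smooth manifolds without boundary, deformations of this kind were constructed by stochastic differential equations in \cite{ACT}. Pairs of Brownian motions on smooth manifolds with Kato bounded Ricci curvature were coupled in \cite{BG}. Our construction uses neither parallel transport nor any regularity of $\kappa$. Unlike the bound in \cite{BHS}, ours compares time $t$ with time $0$ only.

\section{Preliminaries}

\paragraph*{Notation}
We use the tangent module $L^2(TX)$ of \cite{Gig}. Let $\LL$ be the algebra of functions $c+f$ with $c\in\R$, $f\in W^{1,2}\cap L^\infty$ and $|\nabla f|\in L^\infty$. In quotients such as $|J|^2/u$ we put $0/0:=0$. In integrals against $\kappa$, Sobolev functions are replaced by their quasi-continuous versions.

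\paragraph*{Sobolev functions and curves}
We use the following facts.
\begin{enumerate}[label=\alph*.]
\item \textbf{Weak gradients} \cite{AGS13,AGS14}. Let $f\in W^{1,2}$ and let $\pi$ be a test plan. For $\pi$-a.e.\ $\gamma$, the function $f\circ\gamma$ has an absolutely continuous version with $|(f\circ\gamma)'|\le|\nabla f|(\gamma)\,|\dot\gamma|$. At each fixed $s$, this version equals $f(\gamma_s)$ $\pi$-a.e. Moreover, $|\nabla f|$ is the least $G\in L^2$ such that
\[
\int|f(\gamma_1)-f(\gamma_0)|\dd\pi\le\int_0^1\!\!\int G(\gamma_s)\,|\dot\gamma_s|\dd\pi\dd s
\]
for all test plans. There are Lipschitz functions $f_n$ of bounded support with $f_n\to f$ in $W^{1,2}$ and $\lip f_n\to|\nabla f|$ in $L^2$.

\item \textbf{Superposition} \cite[Theorem 7.1]{AT}. Let $(\lambda_s)$ be a weakly continuous curve of probability measures on $\R^\N$. Let $c=(c_i)$ be Borel with $\int_0^1\!\int|c_i|\dd\lambda_s\dd s<\infty$ for all $i$. Suppose that $\frac{\mathrm d}{\mathrm ds}\int\Phi\dd\lambda_s=\int\sum_ic_i\,\partial_i\Phi\dd\lambda_s$ in the sense of distributions, for smooth cylindrical $\Phi$. Then the $\lambda_s$ are the marginals of a probability measure on integral curves of $c$. If the $\lambda_s$ live on $[0,1]^\N$, it suffices to test with polynomials.

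\item \textbf{Coordinates.} Let $(x_j)$ be dense in $X$ and $\chi_j:=(1-\dist(\cdot,x_j))^+$. Then $\chi_j\in\LL$, $|\nabla\chi_j|\le1$, and $\iota:=(\chi_j)_j$ maps $(X,\dist\wedge1)$ isometrically onto a closed subset of $\ell^\infty$. Suppose a curve $y$ has absolutely continuous coordinates with $\sup_j|y_j'|\le v\in L^1$, and lies in $\iota(X)$ at rational times. Then $y=\iota\circ\gamma$ for an absolutely continuous curve $\gamma$ with $|\dot\gamma|\le v$.

\item \textbf{Continuity equation.} Let $\m$ be finite. A \emph{solution} is a pair $(u,J)$ of uniformly bounded probability densities $u_s$ and vector fields $J_s$ with $\iint|J|^2/u\dd\m\dd s<\infty$ and
\begin{equation}\label{CE}
\int f\,(u_b-u_a)\dd\m=\int_a^b\!\!\int\langle\nabla f,J_s\rangle\dd\m\dd s\quad\text{for all }f\in W^{1,2}\text{ and }a<b.
\end{equation}
Every test plan has the marginals of a solution with
\[
\iint h\,\frac{|J|^2}u\dd\m\dd s\le\iint h(s,\gamma_s)\,|\dot\gamma_s|^2\dd\pi\dd s\quad\text{for all Borel }h\ge0,
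\]
see \cite[Section 2.3]{Gig} and \cite{GH}. Conversely, every solution has the marginals of a test plan with $|\dot\gamma_s|\le(|J_s|/u_s)(\gamma_s)$. This follows from b and c, with $c_j=\langle\nabla\chi_j,J\rangle/u$.

\item \textbf{Chain rule.} Let $\m$ be finite. Suppose that $u\ge0$ is bounded and lies in $L^2(a,b;W^{1,2})$, and that \eqref{CE} holds with $J\in L^2(a,b;L^2(TX))$. For $\eta>0$, mollification in $s$ shows that $E_\eta(s):=\int(u_s+\eta)\log(u_s+\eta)\dd\m$ is absolutely continuous, with derivative $\int\langle J,\nabla u\rangle/(u+\eta)\dd\m$. Hence, for bounded Borel $\theta\colon[a,b]\to\R$,
\begin{equation}\label{square}
\int_a^b\!\!\int\frac{|J+\theta\nabla u|^2}{u+\eta}\dd\m\dd s=\int_a^b\!\!\int\frac{|J|^2+\theta^2\,\Gamma(u)}{u+\eta}\dd\m\dd s+2\int_a^b\theta E_\eta'\dd s .
\end{equation}
\end{enumerate}

\paragraph*{Feynman--Kac semigroups}
The form $\E$ is strongly local and quasi-regular \cite{Sav}, so that \cite{ERST} applies. For a general distribution, we only need that $A$ is an additive functional and that $\Pt^{q\kappa}_t$ is symmetric. If $\kappa$ is $q$-moderate, then $\Pt^{q\kappa}_t$ is bounded on every $L^r$, locally uniformly in $t$.

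For $\kappa$ in the Kato class we use two more results. First, $\Pt^{2\kappa}_t$ is the semigroup of the closed semibounded form
\[
\E^{2\kappa}(f,g)=\E(f,g)+2\int fg\dd\kappa .
\]
Its domain is $W^{1,2}$, with an equivalent norm \cite{SV}. Second, the gradient estimate improves itself \cite[Sections 3 and 6]{ERST}:
\begin{equation}\label{self}
\GE_2(\kappa)\quad\Longrightarrow\quad\GE_1(\kappa).
\end{equation}

\begin{lma}\label{weights}
Let $\m$ be finite, $\kappa$ in the Kato class, and $g\in W^{1,2}$. As $t\downarrow0$,
\[
\|w_t-1\|_2=o(\sqrt t),\qquad\Big|\int(w_t-1)\,g\dd\m\Big|\le Ct\,\|g\|_{W^{1,2}},\qquad\frac1t\int(1-w_t)\,g\dd\m\to2\int g\dd\kappa .
\]
\end{lma}

\begin{proof}
Both $1$ and $g$ lie in the domain of $\E^{2\kappa}$, and $\E^{2\kappa}(1,g)=2\int g\dd\kappa$. For $t\le1$ and $\lambda$ in the spectrum of this form, $|1-\e^{-t\lambda}|$ and its square are at most $Ct(1+|\lambda|)$. The claims follow from the spectral theorem and dominated convergence.
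\end{proof}

\section{Gradient estimates, entropy convexity, and contraction}

In this section, $\m\in\mathscr P_2(X)$ and $\kappa$ is any $2$-moderate distribution. By the Cauchy--Schwarz inequality, $\GE_1(\kappa)$ implies
\begin{equation}\label{WG}
\Gamma(\Pt_tf)\le w_t\,\Pt_t\Gamma(f)\quad\text{for all }f\in W^{1,2}\text{ and }t>0 .
\end{equation}
We show that \eqref{WG}, $\CD(\kappa,\infty)$ and $\WC(\kappa)$ are equivalent.

\subsection{From gradient estimates to CD}

We run the heat flow for a time that depends on the parameter of the curve. For constant curvature, this device is used in \cite{DS,AGS15}, and with the Fisher information retained in \cite{MTV}.

\begin{prop}\label{toCD}
The estimate \eqref{WG} implies $\CD(\kappa,\infty)$.
\end{prop}

\begin{proof}
If $\sigma=0$, take $\pi'=\pi$. Otherwise $\tau$ is concave and Lipschitz, $-\tau''=\sigma$, and $\tau(s)\ge c\min\{s,1-s\}$ for some $c>0$. Let $(\rho,j)$ be the solution associated with $\pi$, and put $u_s:=\Pt_{\tau(s)}\rho_s$. These densities are uniformly bounded, and $u$ is bounded in $W^{1,2}$ locally in $(0,1)$.

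We first check continuity at the endpoints. From $\E(\Pt_\tau f)\le\|f\|_2^2/\tau$ and \eqref{CE},
\[
\|\Pt_{\tau(s)}(\rho_s-\rho_0)\|_2\le\tau(s)^{-1/2}\int_0^s\|j_r\|_2\dd r=o(1)\quad\text{as }s\downarrow0 .
\]
Hence $u_s\to\rho_0$ in $L^2$ as $s\downarrow0$. Likewise $u_s\to\rho_1$ as $s\uparrow1$.

For $f\in W^{1,2}$, the product rule gives
\[
\frac{\mathrm d}{\mathrm ds}\int fu_s\dd\m=-\tau'(s)\,\E(f,u_s)+\ell_s(f),\qquad\ell_s(f):=\int\langle\nabla\Pt_{\tau(s)}f,j_s\rangle\dd\m .
\]
By \eqref{WG} and the symmetry of the heat flow,
\[
\ell_s(f)^2\le\int w_{\tau(s)}\frac{|j_s|^2}{\rho_s}\dd\m\,\int\Gamma(f)\,u_s\dd\m .
\]
Apply the Riesz theorem in $L^2(0,1;L^2(TX))$ to the fields $\sqrt{u_s}\,\nabla f_s$, where $s\mapsto f_s$ is a step function. It yields $U$ with
\[
\ell_s(f)=\int\langle\nabla f,U_s\rangle\dd\m\quad\text{and}\quad\iint\frac{|U|^2}u\dd\m\dd s\le\Act_\tau(\pi).
\]
Thus $J:=U-\tau'\nabla u$ satisfies \eqref{CE} inside $(0,1)$.

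Use \eqref{square} with $\theta=\tau'$ on $[\alpha,1-\alpha]$, integrate its last term by parts, and let $\alpha\downarrow0$. Since $E_\eta$ is continuous at $0$ and $1$, and since $\tau'(0)=\int(1-r)\dd\sigma$ and $\tau'(1)=-\int r\dd\sigma$, we obtain
\[
\iint\frac{|J|^2+\tau'^2\,\Gamma(u)}{u+\eta}\dd\m\dd s+2\int\big[E_\eta(r)-(1-r)E_\eta(0)-rE_\eta(1)\big]\dd\sigma(r)\le\Act_\tau(\pi).
\]
As $\eta\downarrow0$, the first term converges monotonically, and $E_\eta(s)\to\Ent(u_s\m)$ uniformly in $s$. So $(u,J)$ is a solution on $[0,1]$, and an associated test plan $\pi'$ satisfies \eqref{CD}.
\end{proof}

\subsection{From CD to contraction}

\begin{prop}\label{toWC}
The condition $\CD(\kappa,\infty)$ implies $\WC(\kappa)$.
\end{prop}

\begin{proof}
Fix $\pi$, $t>0$ and $\alpha\in(0,1/4)$. Reparameterize the curves of $\pi$ affinely on $[\alpha,1-\alpha]$, and let them rest outside this interval. Apply \eqref{CD} to the resulting plan with $\sigma=(t/\alpha)(\delta_\alpha+\delta_{1-\alpha})$. Then
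\[
\tau(s)=t\min\{s/\alpha,\,1,\,(1-s)/\alpha\}.
\]
Let $\nu_s$ be the marginals of $\pi'$. Restrict the solution associated with $\pi'$ to $[0,\alpha]$, rescale it to $[0,t]$, and call the result $(u,J)$. Its Fisher information is integrable by \eqref{CD}, so $u\in L^2(0,t;W^{1,2})$. Put $Z:=J+\nabla u$. By \eqref{square} with $\theta=1$ and $\eta\downarrow0$,
\[
D_0:=\int_0^t\!\!\int\frac{|Z|^2}u\dd\m\dd r=\int_0^t\!\!\int\frac{|J|^2+\Gamma(u)}u\dd\m\dd r+2\Ent(\nu_\alpha)-2\Ent(\mu_0).
\]
Define $D_1\ge0$ in the same way from the reversed curve on $[1-\alpha,1]$. Then \eqref{CD} gives
\begin{equation}\label{trap}
\frac t\alpha\,(D_0+D_1)+\frac{W_2^2(\nu_\alpha,\nu_{1-\alpha})}{1-2\alpha}\le\frac{\Act_t(\pi)}{1-2\alpha}.
\end{equation}
In particular, $D_0,D_1\to0$ as $\alpha\downarrow0$.

Let $f$ be Lipschitz with bounded support, $f_r:=\Pt_{t-r}f$, and $G^2:=\int_0^t\!\int\Gamma(f_r)u_r\dd\m\dd r$, which is finite. We have
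\begin{align*}
\frac{\mathrm d}{\mathrm dr}\int f_ru_r\dd\m&=\int\langle\nabla f_r,Z_r\rangle\dd\m,\\
\frac{\mathrm d}{\mathrm dr}\int f_r^2u_r\dd\m&=2\int\Gamma(f_r)\,u_r\dd\m+2\int f_r\,\langle\nabla f_r,Z_r\rangle\dd\m .
\end{align*}
The second identity gives $2G^2\le\|f\|_\infty^2+2\|f\|_\infty G\sqrt{D_0}$, so $G$ stays bounded as $\alpha\downarrow0$. The first then gives
\[
\Big|\int f\dd\nu_\alpha-\int f\dd\Ht_t\mu_0\Big|\le G\sqrt{D_0}\to0 .
\]
Hence $\nu_\alpha\to\Ht_t\mu_0$ weakly, and similarly $\nu_{1-\alpha}\to\Ht_t\mu_1$. We conclude by \eqref{trap} and the lower semicontinuity of $W_2$.
\end{proof}

\subsection{From contraction to gradient estimates}

\begin{prop}\label{toWG}
The estimate $\WC(\kappa)$ implies \eqref{WG}.
\end{prop}

\begin{proof}
Let $\pi$ be a test plan. Applying $\WC(\kappa)$ on subintervals, we see that $s\mapsto\Ht_t\mu_s$ is absolutely continuous in $W_2$, with squared speed at most $\int w_t(\gamma_s)|\dot\gamma_s|^2\dd\pi$. By Lisini's theorem \cite{Lis}, this curve is represented by a plan whose mean squared speed obeys the same bound. That plan is a test plan, because the densities are bounded. Hence, for $f\in W^{1,2}$, $a<b$ and $\lambda>0$,
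\[
\int\big(\Pt_tf(\gamma_b)-\Pt_tf(\gamma_a)\big)\dd\pi\le\frac12\int_a^b\!\!\int\Big(\lambda\,w_t(\gamma_s)\,|\dot\gamma_s|^2+\frac1\lambda\,\Pt_t\Gamma(f)(\gamma_s)\Big)\dd\pi\dd s .
\]
The same holds for $-f$, and for $\pi$ conditioned on any set of positive measure. The inequality therefore holds along $\pi$-a.e.\ curve, for all rational $a,b,\lambda$. Differentiating in $b$ and optimizing over $\lambda$ gives
\[
|(\Pt_tf\circ\gamma)'|\le\big(w_t\,\Pt_t\Gamma(f)\big)^{1/2}(\gamma)\,|\dot\gamma| .
\]
Now \eqref{WG} follows from the minimality of $|\nabla\Pt_tf|$.
\end{proof}

\section{From entropy convexity to Bochner's inequality}\label{sec:bochner}

In this section, $\m\in\mathscr P_2(X)$ and $\kappa$ is in the Kato class. The set $\Test$ is invariant under the heat flow, and it is dense in $W^{1,2}$ by semigroup mollification. If (R1) holds, the formula $f=\int_0^\infty\e^{-t}\Pt_t(f-\Delta f)\dd t$ gives
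\begin{equation}\label{testlip}
\|\nabla f\|_\infty\le C\big(\|f\|_\infty+\|\Delta f\|_\infty\big)\quad\text{for }f\in\Test.
\end{equation}

\subsection{Regularity}

The second half of the next proof is a finite difference version of \cite[Lemma 3.2]{Sav}.

\begin{lma}\label{regular}
If \eqref{WG} holds, the space is regular.
\end{lma}

\begin{proof}
For bounded $f$ and $t\le1$, by \eqref{WG} and the boundedness of the weights,
\[
\Pt_t(f^2)-(\Pt_tf)^2=2\int_0^t\Pt_r\Gamma(\Pt_{t-r}f)\dd r\ge\frac tC\,\Gamma(\Pt_tf).
\]
Together with the semigroup property, this proves (R1).

Let $f\in\Test$. Then $g:=\Gamma(f)$ is bounded by \eqref{testlip}. Put $Q_t:=t^{-1}\int g\,(g-\Pt_tg)\dd\m$. The spectral theorem gives $\E(\Pt_tg)\le Q_t$ and $\|g-\Pt_tg\|_2^2\le tQ_t$. Since $\Delta f\in W^{1,2}$, we also have $\|g-\Gamma(\Pt_tf)\|_1\le Ct$. Hence, by \eqref{WG} and Lemma \ref{weights}, for small $t$,
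\begin{align*}
tQ_t&\le Ct+\int g\,(w_t-1)\,\Pt_tg\dd\m\\
&=Ct+\int(w_t-1)(\Pt_tg)^2\dd\m+\int(w_t-1)\,\Pt_tg\,(g-\Pt_tg)\dd\m\le Ct\big(1+\sqrt{Q_t}\big).
\end{align*}
So $Q_t$ stays bounded as $t\downarrow0$, which means that $g\in W^{1,2}$.
\end{proof}

\subsection{Second variation along approximate geodesics}

\begin{prop}\label{bochner}
Let the space be regular and satisfy $\CD_0(\kappa,\infty)$. Then for all $\varphi\in\Test$ and all nonnegative $\rho\in W^{1,2}$,
\begin{equation}\label{BE}
-\frac12\,\E\big(\Gamma(\varphi),\rho\big)-\int\rho\,\Gamma(\varphi,\Delta\varphi)\dd\m\ge\int\rho\,\Gamma(\varphi)\dd\kappa .
\end{equation}
\end{prop}

\begin{proof}
Both sides are linear and $W^{1,2}$-continuous in $\rho$. We may thus assume that $\rho\in\LL$ is a probability density bounded away from $0$. Fix $\delta,\eta>0$. The symbols $O$ and $o$ will refer to $h\downarrow0$ with $\delta$ and $\eta$ fixed, uniformly in $|r|\le h$. Constants $C$ may depend on $\delta$, but not on $h$ or $\eta$.

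\emph{Step 1: a curve and a potential.} Put
\begin{gather*}
\dot\rho:=-\dive(\rho\nabla\varphi)=-\rho\,\Delta\varphi-\Gamma(\rho,\varphi)\in L^\infty,\\
a:=\delta\log\rho-\tfrac12\Gamma(\varphi)\in W^{1,2}\cap L^\infty,\qquad b:=\delta\,\dot\rho/\rho-\Gamma(\varphi,a)\in L^2 .
\end{gather*}
Finite sums of fields $g\nabla f$ with $g\in\LL$ and $f\in\Test$ are dense in $L^2(TX)$. They are bounded and have bounded divergence. Choose such a sum $j$, and a function $\ddot\psi\in\LL$, with
\[
\|j-\dot\rho\,\nabla\varphi-\rho\nabla a\|_2\le\eta,\qquad\|\ddot\psi-b\|_2\le\eta .
\]
Put $\ddot\rho:=-\dive j$ and $\dot\psi:=\Pt_{h^2}a$. By the spectral theorem and (R1),
\begin{equation}\label{psi}
\|\dot\psi-a\|_2=o(h),\qquad\|\nabla\dot\psi-\nabla a\|_2=o(1),\qquad h\,\|\nabla\dot\psi\|_\infty\le C .
\end{equation}
For $|r|\le h$, define
\[
\rho_r:=\rho+r\dot\rho+\tfrac{r^2}2\ddot\rho,\qquad V_r:=\frac{\rho\nabla\varphi+rj}{\rho_r},\qquad\psi_r:=\varphi+r\dot\psi+\tfrac{r^2}2\ddot\psi .
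\]
For small $h$, the densities $\rho_r$ lie between $\rho/2$ and $2\rho$, and $(\rho_r,\rho_rV_r)$ is a solution on $[-h,h]$. Write $E(r):=\Ent(\rho_r\m)$.

\emph{Step 2: the convexity inequality.} Rescale this solution to $[0,1]$, and apply $\CD_0(\kappa,\infty)$ to an associated test plan, with $\sigma$ equal to $4\delta h^2$ times Lebesgue measure. Scaling back, we get a solution $(u,J)$ on $[-h,h]$ with $u_{\pm h}=\rho_{\pm h}$ and
\begin{equation}\label{scaled}
\frac12\iint\frac{|J|^2}u+\delta\iint u\log u\le\delta h\big(E(-h)+E(h)\big)+\frac12\iint w_{\tau(r)}|V_r|^2\rho_r .
\end{equation}
Here $\tau(r)=\delta(h^2-r^2)/2$, and double integrals are taken over $[-h,h]\times X$.

We bound the left-hand side from below. Put $H_r:=\partial_r\psi_r+\Gamma(\psi_r)/2$. Computing $\int(\psi_h\rho_h-\psi_{-h}\rho_{-h})\dd\m$ along each of the two solutions gives
\[
\iint\Big(H_r+\frac12|V_r|^2-\frac12|V_r-\nabla\psi_r|^2\Big)\rho_r=\iint\big(u\,\partial_r\psi+\langle\nabla\psi,J\rangle\big)\le\iint\Big(Hu+\frac{|J|^2}{2u}\Big).
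\]
Put $R_r:=H_r/\delta-\log\rho_r$. Young's inequality $u\log(u/\rho_r)-u\ge uR_r-\rho_r\e^{R_r}$ gives
\[
\int u_r\log u_r\dd\m-\frac1\delta\int H_r\,(u_r-\rho_r)\dd\m\ge E(r)-\int\big(\e^{R_r}-1-R_r\big)\rho_r\dd\m .
\]
Inserting both bounds into \eqref{scaled} eliminates $(u,J)$:
\begin{multline}\label{key}
\delta\Big(\int_{-h}^hE\dd r-hE(-h)-hE(h)\Big)+\frac12\iint(1-w_{\tau(r)})\,|V_r|^2\rho_r\\
\le\frac12\iint|V_r-\nabla\psi_r|^2\rho_r+\delta\iint\big(\e^{R_r}-1-R_r\big)\rho_r .
\end{multline}

\emph{Step 3: the right-hand side of \eqref{key}.} With remainders measured in $L^\infty$,
\begin{align*}
V_r-\nabla\psi_r&=r\Big(\frac{j-\dot\rho\,\nabla\varphi}\rho-\nabla\dot\psi\Big)+O(h^2),\\
\delta R_r&=(\dot\psi-a)+r\Big(\ddot\psi-\delta\frac{\dot\rho}\rho+\Gamma(\varphi,\dot\psi)\Big)+\frac{r^2}2\,\Gamma(\dot\psi)+O(h^2).
\end{align*}
By \eqref{psi}, $\|R_r\|_\infty\le C+O(h)$. The functions $h|\nabla\dot\psi|$ are bounded and tend to $0$ in measure, while $\Gamma(\dot\psi)$ converges in $L^1$. Therefore
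\[
\|h^2\,\Gamma(\dot\psi)\|_2^2=h^2\int\big(h|\nabla\dot\psi|\big)^2\,\Gamma(\dot\psi)\dd\m=o(h^2).
\]
By \eqref{psi} and the choice of $j$ and $\ddot\psi$, both $V_r-\nabla\psi_r$ and $R_r$ then have $L^2$-norm at most $C\eta h+o(h)$. Since $R_r$ is bounded, the right-hand side of \eqref{key} is at most $C\eta^2h^3+o(h^3)$.

\emph{Step 4: the left-hand side of \eqref{key}.} The function $E$ is smooth, so the first term equals $-\frac23\delta h^3E''(0)+o(h^3)$. Next, $|V_r|^2\rho_r=\rho\,\Gamma(\varphi)+O(h)$ in $L^\infty$, and $\rho\,\Gamma(\varphi)\in W^{1,2}$. By Lemma \ref{weights}, $\|1-w_{\tau(r)}\|_2=o(h)$, and the second term equals
\[
\int_{-h}^h\tau(r)\dd r\,\int\rho\,\Gamma(\varphi)\dd\kappa+o(h^3)=\frac23\,\delta h^3\int\rho\,\Gamma(\varphi)\dd\kappa+o(h^3).
\]
Dividing \eqref{key} by $\frac23\delta h^3$ and letting $h\downarrow0$, we find
\[
\int\rho\,\Gamma(\varphi)\dd\kappa\le E''(0)+C\eta^2=\int\frac{\langle j,\nabla\rho\rangle+\dot\rho^2}\rho\dd\m+C\eta^2 .
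\]
As $\eta\downarrow0$, the right-hand side tends to
\begin{align*}
\int\dot\rho\,\frac{\Gamma(\varphi,\rho)+\dot\rho}\rho\dd\m+\E(a,\rho)&=-\int\dot\rho\,\Delta\varphi\dd\m+\E(a,\rho)\\
&=-\int\rho\,\Gamma(\varphi,\Delta\varphi)\dd\m-\frac12\,\E\big(\Gamma(\varphi),\rho\big)+\delta\,I(\rho\m).
\end{align*}
Letting $\delta\downarrow0$ proves \eqref{BE}.
\end{proof}

\subsection{From Bochner's inequality to the taming condition}

\begin{cor*}\end{cor*}
\begin{prop}\label{tamed}
A regular space satisfying $\CD_0(\kappa,\infty)$ is tamed by $\kappa$.
\end{prop}

\begin{proof}
We use the classical semigroup interpolation. Let $f\in\Test$, $0\le\rho\in L^2$ and $t>0$. Put $f_s:=\Pt_{t-s}f$ and $\rho_s:=\Pt_s^{2\kappa}\rho$. The curve $s\mapsto f_s$ is $C^1$ in $W^{1,2}$, and its gradients are uniformly bounded by \eqref{testlip}. Hence $s\mapsto\Gamma(f_s)$ is Lipschitz and differentiable in $L^2$. The function $F(s):=\int\rho_s\Gamma(f_s)\dd\m$ is continuous on $[0,t]$. On $(0,t)$, by (R2) and \eqref{BE},
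\[
F'(s)=-\E^{2\kappa}\big(\rho_s,\Gamma(f_s)\big)-2\int\rho_s\,\Gamma(f_s,\Delta f_s)\dd\m\ge0 .
\]
Since $\rho$ is arbitrary, $\Gamma(\Pt_tf)\le\Pt^{2\kappa}_t\Gamma(f)$. The density of $\Test$ gives $\GE_2(\kappa)$, and \eqref{self} gives $\GE_1(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{plain}]
Property (i) implies \eqref{WG}. By Propositions \ref{toCD}, \ref{toWC} and \ref{toWG}, the estimate \eqref{WG} is equivalent to (ii) and to (iii). By Lemma \ref{regular} and Proposition \ref{toCD}, it implies regularity and $\CD_0(\kappa,\infty)$. These two imply (i) by Proposition \ref{tamed}. This proves Theorem \ref{plain} and the equivalence of (i), (ii) and (iii).

By Jensen's inequality and \eqref{self}, the estimates $\GE_q(\kappa)$, $q\in[1,2]$, are all equivalent when $\kappa$ is in the Kato class. The remaining assertions of Theorem \ref{main} therefore follow from Theorem \ref{duality}, whose proof below does not use the present section.
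\end{proof}

\section{Duality and pathwise coupling}\label{sec:coupling}

From now on, $\m$ may be infinite, $q\in[1,2]$, and $\kappa$ is an arbitrary $q$-moderate distribution.

We shall repeatedly \emph{freeze coefficients}, as follows. For $g_1,\dots,g_n\in\LL$, fix Borel versions of the functions $\Gamma(g_k,g_l)$. Then $|\sum_k\alpha_k\nabla g_k|(x)$ is continuous in $\alpha\in\R^n$. If an inequality between quantities continuous in $\alpha$ holds a.e.\ for each rational $\alpha$, it holds outside a single null set for all $\alpha$. We may then let $\alpha$ depend on the point.

\subsection{Gradient estimates on path space}

Let $F$ be a polynomial in finitely many variables $y_{t,j}$, where $t>0$ and $j\in\N$. We regard it as a function of a path $\omega$ by setting $y_{t,j}=\chi_j(\omega_t)$, and we put $D_tF:=\sum_j|\partial F/\partial y_{t,j}|$. Estimates of the following type are familiar on manifolds, where they are expressed through parallel transport \cite{Hsu97}.

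\begin{lma}\label{path}
Assume $\GE_q(\kappa)$. Then $g(x):=\EE_x[F]$ belongs to $\LL$, and
\[
|\nabla g|(x)\le\sum_t\EE_x\big[\e^{-qA_t}(D_tF)^q\big]^{1/q}\quad\text{for }\m\text{-a.e.\ }x .
\]
\end{lma}

\begin{proof}
By $\GE_q(\kappa)$ and moderateness, $\Pt_t$ preserves $\LL$. We argue by induction on the number of times $t_1<\dots<t_n$ that occur in $F$. The case $n=0$ is trivial. Write
\[
F(\omega)=\sum_k\phi_k(\omega_{t_1})\,G_k(\omega_{t_1+\cdot}),
\]
where the $\phi_k$ are monomials in the $\chi_j$, and the $G_k$ involve only the times $t_i-t_1$, $i\ge2$. With $g_k:=\EE_\cdot[G_k]\in\LL$ and $h:=\sum_k\phi_kg_k\in\LL$, the Markov property gives $g=\Pt_{t_1}h$. Moreover,
\[
\nabla h=\sum_kg_k\nabla\phi_k+\sum_k\phi_k\nabla g_k .
\]

For a function $\Psi$ of $(\omega_{t_1},\dots,\omega_{t_n})$, write $\widehat\Psi:=\Psi(B_0,B_{t_2-t_1},\dots,B_{t_n-t_1})$. Since $|\nabla\chi_j|\le1$, the first sum has norm at most $\EE_x[\widehat{D_{t_1}F}]$ at a.e.\ $x$. For the second sum, apply the induction hypothesis to $\sum_k\alpha_kG_k$ and freeze $\alpha_k=\phi_k(x)$. Using Jensen's inequality for the first sum, we obtain
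\[
|\nabla h|(x)\le\sum_{i=1}^n\EE_x\Big[\e^{-qA_{t_i-t_1}}\big(\widehat{D_{t_i}F}\big)^q\Big]^{1/q}.
\]
Now apply $\GE_q(\kappa)$ at time $t_1$, followed by Minkowski's inequality for the measure $\e^{-qA_{t_1}}\PP_x$. The Markov property and the additivity of $A$ turn the resulting bound into the claim.
\end{proof}

\subsection{From gradient estimates to couplings}

\begin{prop}\label{construct}
The estimate $\GE_q(\kappa)$ implies $\TE_p(\kappa)$.
\end{prop}

\begin{proof}
Fix $\pi$ and $T$, and regard $\PP_x$ as a measure on $\Omega:=X^T$. Put
\[
\lambda_s(\mathrm d\gamma,\mathrm d\omega):=\pi(\mathrm d\gamma)\,\PP_{\gamma_s}(\mathrm d\omega),\qquad\lambda:=\lambda_s\dd s .
\]
The coordinates $z_{r,j}=\chi_j(\gamma_r)$, for rational $r\in[0,1]$, and $y_{t,j}=\chi_j(\omega_t)$, for $t\in T$, define an injective Borel map from $C([0,1];X)\times\Omega$ into a countable product of copies of $[0,1]$. Its image and inverse are Borel, so we may regard $\lambda_s$ as a measure on this cube. By Lemma \ref{path} and fact a, integrals of polynomials against $\lambda_s$ are continuous in $s$. Thus $(\lambda_s)$ is weakly continuous. We construct a velocity field for it.

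\emph{Step 1: a bounded functional.} For a finitely supported family $\mathbf h=(h_{t,j})$ of bounded Borel functions of $(s,\gamma,\omega)$, define the seminorm
\[
N(\mathbf h):=\sum_t\int_0^1\!\!\int|\dot\gamma_s|\;\EE_{\gamma_s}\Big[\e^{-qA_t}\Big(\sum_j|h_{t,j}|\Big)^q\Big]^{1/q}\dd\pi\dd s .
\]
It is finite by moderateness. Consider finite sums $\Psi=\sum_ka_k(s)\,b_k(z)\,F_k(y)$, with $a_k\in C^1_{\mathrm c}((0,1))$ and polynomials $b_k,F_k$. With $g_k:=\EE_\cdot[F_k]$, we have
\[
L(\Psi):=-\int\partial_s\Psi\dd\lambda=\int_0^1\!\!\int\sum_ka_k(s)\,b_k(z)\,(g_k\circ\gamma)'(s)\dd\pi\dd s .
\]
Apply fact a and Lemma \ref{path} to $\sum_k\alpha_kF_k$, and freeze $\alpha_k=a_k(s)b_k(z)$. Null sets cause no difficulty, since the marginals of $\pi$ are absolutely continuous. We obtain
\[
|L(\Psi)|\le N(\partial_y\Psi),\qquad\partial_y\Psi:=(\partial\Psi/\partial y_{t,j})_{t,j}.
\]
By the Hahn--Banach theorem, $\partial_y\Psi\mapsto L(\Psi)$ extends to a linear functional on all families $\mathbf h$ which is dominated by $N$.

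\emph{Step 2: the velocity.} On each component $(t,j)$, this functional is continuous under bounded pointwise convergence and vanishes on $\lambda$-null functions. It is therefore given by a density $c_{t,j}\in L^1(\lambda)$, and
\begin{equation}\label{CEpath}
-\int\partial_s\Psi\dd\lambda=\int\sum_{t,j}c_{t,j}\,\frac{\partial\Psi}{\partial y_{t,j}}\dd\lambda .
\end{equation}
Fix $t$ and put $v_t:=\sup_j|c_{t,j}|$. Given a bounded Borel function $h\ge0$ and $n\in\N$, take $h_{t,j}=h\operatorname{sign}c_{t,j}$ at the first index $j\le n$ maximizing $|c_{t,j}|$, and let all other components vanish. Letting $n\to\infty$ gives
\begin{equation}\label{vbound}
\int h\,v_t\dd\lambda\le\int_0^1\!\!\int|\dot\gamma_s|\;\EE_{\gamma_s}\big[\e^{-qA_t}h^q\big]^{1/q}\dd\pi\dd s .
\end{equation}
By monotone convergence, this holds for every Borel $h\ge0$.

Taking $h=1$ shows that $v_t\in L^1(\lambda)$. If $q=1$, then \eqref{vbound} says that
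\begin{equation}\label{vinfty}
v_t\le\e^{-A_t}|\dot\gamma_s|\quad\lambda\text{-a.e.}
\end{equation}
If $q>1$, take $h=1_S\,\e^{A_t}\min\{\e^{A_t}v_t,n\}^{p-1}$, where $S$ is any Borel set of pairs $(s,\gamma)$. As $S$ and $n$ are arbitrary, we get
\begin{equation}\label{vp}
\EE_{\gamma_s}\big[\e^{pA_t}v_t^p\big]\le|\dot\gamma_s|^p\quad\text{for a.e.\ }(s,\gamma).
\end{equation}

\emph{Step 3: the deformation.} By \eqref{CEpath}, the curve $(\lambda_s)$ solves the continuity equation with velocity $c_{t,j}$ in the coordinates $y_{t,j}$ and velocity $0$ in the coordinates $z_{r,j}$. Fact b gives a random integral curve $(z,y(s))$ with marginals $\lambda_s$. The constant component $z$ encodes a curve $\gamma$ with law $\pi$.

For $t\in T$, the curve $y_{t,\cdot}(s)$ lies almost surely in $\iota(X)$ at all rational $s$. Its coordinates have speed at most $v_t$, which is almost surely integrable along the curve. By fact c, $y_{t,\cdot}(s)=\iota(B^s_t)$ for an absolutely continuous curve $s\mapsto B^s_t$ with
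\[
|\partial_sB^s_t|\le v_t(s,\gamma,B^s)\quad\text{for a.e.\ }s.
\]
Put $B^s_0:=\gamma_s$. For every $s$, the pair $(\gamma,B^s)$ has law $\lambda_s$. So we have a Brownian deformation of $\pi$, and \eqref{vinfty} or \eqref{vp} gives the required bound.
\end{proof}

\subsection{From couplings to gradient estimates}

\begin{proof}[Proof of Theorem \ref{duality}]
It remains to derive $\GE_q(\kappa)$ from $\TE_p(\kappa)$. Fix $t>0$ and choose $T$ containing $t$. Let $f$ be Lipschitz with bounded support, and put
\[
G_f:=\big(\Pt_t^{q\kappa}(\lip f)^q\big)^{1/q}\in L^2 .
\]
Given a test plan, take the deformation provided by $\TE_p(\kappa)$. By the conditional H\"older inequality, almost surely,
\begin{align*}
|\Pt_tf(\gamma_1)-\Pt_tf(\gamma_0)|&\le\EE\big[\,|f(B^1_t)-f(B^0_t)|\,\big|\,\gamma\big]\\
&\le\int_0^1\EE\big[\e^{-A^s_t}\lip f(B^s_t)\cdot\e^{A^s_t}|\partial_sB^s_t|\,\big|\,\gamma\big]\dd s\le\int_0^1G_f(\gamma_s)\,|\dot\gamma_s|\dd s .
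\end{align*}
Hence $|\nabla\Pt_tf|\le G_f$.

For general $f\in W^{1,2}$, take $f_n$ as in fact a. Then $|\nabla\Pt_tf_n|\to|\nabla\Pt_tf|$ in $L^2$. Since $\Pt^{q\kappa}_t$ is bounded on $L^{2/q}$, Minkowski's inequality shows that $G_{f_n}\to(\Pt_t^{q\kappa}|\nabla f|^q)^{1/q}$ in $L^2$. This proves $\GE_q(\kappa)$.
\end{proof}

\subsection{Extension to all times}

The integrability assumption below holds in the Kato class by Khasminskii's lemma. In particular, it holds for reflected Brownian motion in the setting of \eqref{example}, whatever the sign of the boundary curvature.

\begin{prop}\label{continuous}
Assume $\GE_1(\kappa)$, and suppose that $x\mapsto\EE_x[\sup_{t\le n}\e^{-A_t}]$ is essentially bounded for every $n$. Then the deformation in $\PCP(\kappa)$ extends almost surely to a continuous map on $[0,1]\times[0,\infty)$, and almost surely
\[
\dist\big(B^a_t,B^b_t\big)\le\int_a^b\e^{-A^s_t}\,|\dot\gamma_s|\dd s\quad\text{for all }t\ge0\text{ and }0\le a\le b\le1 .
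\]
\end{prop}

\begin{proof}
The function $S_n(s):=|\dot\gamma_s|\sup_{t\le n}\e^{-A^s_t}$ is almost surely integrable over $[0,1]$, and
\[
\sup_{t\in T,\ t\le n}\dist\big(B^a_t,B^b_t\big)\le\int_a^bS_n(s)\dd s\quad\text{for all }a\le b .
\]
Almost surely, the paths $B^s$ with rational $s$ extend continuously to $[0,\infty)$. By the displayed bound, all paths $B^s$ then extend, and they depend continuously on $s$, locally uniformly in $t$. Almost surely, $t\mapsto A^s_t$ is continuous for a.e.\ $s$. Dominated convergence carries the estimate from $t\in T$ to all $t\ge0$.
\end{proof}

\end{document}
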